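\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{cite}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\diam}{{\rm diam}}

\begin{document}
\title{Optimal transport with a continuum of marginals:\\ the pressure need not be semi-concave}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Lagrange multipliers of optimal transport problems with a continuum of marginals. For Wasserstein barycenters these are uniformly semi-convex, and the regularity theory of Kim and Pass \cite{KP} is built on this fact. Brenier conjectured the corresponding property, semi-concavity of the pressure, for his multi-marginal form of the least action principle for incompressible fluids. We disprove the conjecture. On the cube and on the flat torus, in every dimension, we construct a volume preserving bijection for which, at almost every time, the Hessian of the pressure is not even a measure. The same pressure has no Sobolev regularity of order above $3/2$, and none of order above $1$ uniformly in time. We also show that no closed Riemannian manifold admits a semi-concavity bound independent of the data.
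\end{abstract}

\tableofcontents

\section{Introduction}\label{sec: intro}

This paper concerns the regularity of the Lagrange multipliers in optimal transport problems with a continuum of marginals.

Two such problems have been studied in depth. The first is the Wasserstein barycenter of a probability measure $\Omega$ on the space $P(M)$ of probability measures on a compact Riemannian manifold $M$ \cite{AC, P13, KP}. It amounts to choosing a random family of points of least variance, containing one point with law $\mu$ for each $\mu$. The multiplier of the constraint indexed by $\mu$ is a Kantorovich potential, and however rough the data are, these potentials are semi-convex with a constant depending only on $M$. Kim and Pass \cite{KP} use this one-sided bound to differentiate the potentials twice and to balance their Hessians against one another; their density estimates and Jensen inequalities come out of this balance. The conclusions have since been carried over to non-smooth spaces \cite{HLZ}.

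The second problem is older, and is the subject of this paper. Here the marginals are indexed by time, all of them equal the normalized volume, and the cost couples only neighbouring times. It is Brenier's relaxation \cite{B89} of Arnold's problem \cite{Ar} of finding shortest paths in the group of volume preserving diffeomorphisms.

\begin{definition}[\bf Incompressible flows and minimizers]\label{def: flow}
A \emph{flow} is a probability measure $\Pi$ on $C([0,1];M)$ with finite action
$$
\A(\Pi)=\int \frac12\int_0^1|\dot\gamma_t|^2\,dt\,d\Pi(\gamma).
$$
It is \emph{incompressible} if $\gamma_t$ has law $\vol$ for every $t$. A \emph{plan} is a probability measure $\eta$ on $M\times M$ with both marginals equal to $\vol$. A \emph{minimizer} for $\eta$ is a flow of least action among the incompressible flows for which $(\gamma_0,\gamma_1)$ has law $\eta$.
\end{definition}

A volume preserving map $h$ is identified with the plan $({\rm Id},h)_\#\vol$. The relaxation is needed because classical shortest paths may fail to exist \cite{Sh}. Minimizers exist on the cube and on the torus \cite{B89}. They need not be unique \cite{BFS}, but they all share the same multiplier, the \emph{pressure} $p$, which formally drives the particles through Euler's equation $\ddot\gamma_t=-\nabla p(t,\gamma_t)$ \cite{B93, AF09}.

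It is natural to ask whether the estimate underlying \cite{KP} holds for this multiplier. If time is discretized with step $\tau$, each position is a barycenter of its two neighbours, perturbed by the pressure, and the usual argument gives $\nabla^2p\le C\tau^{-2}$. This bound is lost as $\tau\to0$. Some regularity nevertheless survives, with no assumption on the data. Brenier \cite{B99} proved that $\nabla p$ is a locally finite measure, and Ambrosio and Figalli \cite{AF08} improved this to $p\in L^2_{loc}((0,1);BV_{loc})$, which is still the best general result known to us. In the other direction, Brenier \cite{B13} gave an example where $p$ is semi-concave in space but not $C^2$. He conjectured that this is the worst that can happen: the pressure should always be semi-concave in space, so that its Hessian is a measure (see \cite{B13, B20}).

Our main result is that {\bf Brenier's conjecture is false, in every dimension}: see {\bf Theorem~\ref{thm: main}}. We construct a volume preserving bijection of the cube, or of the torus, such that for almost every time $t$ the Hessian of $p(t,\cdot)$ is not a measure. No weakening of the conjecture by a time dependent constant can therefore hold.

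The same example gives {\bf upper limits on the Sobolev regularity of the pressure}. It fails to lie in $L^q_{loc}((0,1);W^{s,1}_{loc})$ whenever
$$
s>\min\Big\{\frac32,\ 1+\frac1q\Big\}.
$$
So at most half a derivative can be added to the Ambrosio-Figalli theorem, and no positive fraction of a derivative can be added uniformly in time.

The phenomenon is not tied to flat geometry. In the setting of \cite{KP}, we prove that {\bf no closed Riemannian manifold admits a semi-concavity bound independent of the data}: see {\bf Theorem~\ref{thm: manifold}}.

The mechanism is borrowed from the plasma echo \cite{GOM, MV}: fine oscillations in phase space can be invisible in the density at one time and reappear at another. We hide such an oscillation, of frequency $k$, in the plan. To cancel it the particles must be displaced by about $1/k$, at a cost of order $k^{-2}$. By duality, the pressure must account for this cost. But the oscillation shows in the density only weakly, or only briefly, so the pressure has to be much larger than $k^{-2}$ at frequency $k$, which semi-concavity forbids. We never need to compute the minimizer. To pass from one frequency to infinitely many, we show by a rearrangement argument that invariant intervals decouple exactly (Theorem~\ref{thm: decoupling}).

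Some questions remain open. We do not decide where, between $1$ and $3/2$, the optimal exponent lies for $q=2$. Our map is discontinuous, so the conjecture may still hold for smooth data, with constants depending on the data. On a general manifold we exclude uniform bounds, but we do not construct a single plan with an irregular pressure.

{\bf Organization of the paper:}
Section~\ref{sec: prelim} fixes notation and collects some elementary facts. In Section~\ref{sec: interval} we develop three properties of the problem on an interval: duality, stability and decoupling. Section~\ref{sec: single} contains the lower bound on the pressure at one frequency. These are combined in Section~\ref{sec: main} to give the counterexample. Section~\ref{sec: manifold} treats closed Riemannian manifolds.

\section{Notation, definitions, and preliminary results}\label{sec: prelim}

\subsection{Notation and assumptions}

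We use the following conventions.
\begin{itemize}
\item $M$ is an interval, a cube or a closed connected Riemannian manifold, and $\vol$ is its volume measure, normalized to have mass $1$.
\item $\E$ denotes expectation with respect to the flow under discussion. The \emph{plan of a flow} is the law of $(\gamma_0,\gamma_1)$.
\item A flow \emph{has density} $\rho$ if $\gamma_t$ has law $\rho(t,\cdot)\vol$ for every $t$.
\item $J=[\frac14,\frac34]$ is a fixed interval of times.
\item $c$ and $C$ are positive constants, independent of the frequency $k$, which may change from line to line.
\end{itemize}

\begin{definition}[\bf Pressure]\label{def: pressure}
A \emph{pressure} for the plan $\eta$ is a distribution $p$ on $(0,1)\times{\rm int}\,M$ such that
\begin{equation}\label{eq: Euler}
\E\int_0^1\dot\gamma_t\cdot(\partial_tw+\nabla_{\dot\gamma_t}w)(t,\gamma_t)\,dt=-\langle p,{\rm div}\,w\rangle
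\end{equation}
for every minimizer and every smooth, compactly supported, time dependent vector field $w$. Functions are identified with distributions using $d\vol\,dt$.
\end{definition}

On the cube and the flat torus, every volume preserving map has a pressure \cite{B93, B99, AF09}. By \eqref{eq: Euler}, any one minimizer determines it, up to the addition of a distribution depending only on $t$.

\subsection{Existence of minimizers}

The action of a path is lower semi-continuous for uniform convergence and has compact sublevel sets. Hence flows with bounded action form a tight family, $\A$ is lower semi-continuous for weak convergence, and a minimizer exists as soon as there is one competitor. On an interval a competitor is supplied by a construction from \cite{B89}.

\begin{lemma}[\bf Connecting flows]\label{lem: connect}
Every plan on an interval of length $\ell$ is the plan of an incompressible flow with action at most $2\ell^2$.
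\end{lemma}

\begin{proof}
Take the interval to be $[0,\ell]$, and let $(X,Y)$ be distributed according to the plan. Let $\epsilon$ be a uniform random sign and $U$ a uniform point of the circle $\R/2\ell\Z$, with $(X,Y)$, $\epsilon$ and $U$ independent. Travel along shortest arcs from $\epsilon X$ to $U$ during $[0,\frac12]$, and from $U$ to $\epsilon Y$ during $[\frac12,1]$. Each of the pairs $(\epsilon X,U)$ and $(U,\epsilon Y)$ is uniform on the square of the circle. By rotation invariance, the position is uniform at every time. The speed is at most $2\ell$. The distance of this path from $0$ is the required flow.
\end{proof}

We also note that minimizers can be restricted in time. If $\Pi$ is a minimizer and $[u,u+\lambda]\subset[0,1]$, then the law of $t\mapsto\gamma_{u+\lambda t}$ is a minimizer for its own plan. Indeed, a cheaper flow with that plan could be inserted into $\Pi$ by conditioning on $(\gamma_u,\gamma_{u+\lambda})$.

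\subsection{Second differences}

For an integrable function $f$ of one variable, write $\delta_y^2f(x)=f(x+y)+f(x-y)-2f(x)$. For a compact interval $K$ and an open interval $U$, set
\begin{align*}
m(f,r;K)&=\sup_{0<y\le r}\int_K|\delta_y^2f|\,dx,\\
V(f;U)&=\sup\Big\{\int f\psi''\,dx \ \Big|\ \psi\in C_c^\infty(U),\ |\psi|\le1\Big\}.
\end{align*}
Thus $V(f;U)$ is the total variation of $f''$ in $U$, and is infinite if $f''$ is not a finite measure there. For functions on $[-1,1]$ and $r\le\frac14$, we abbreviate
$$
m(f,r)=m(f,r;[-\tfrac12,\tfrac12]),\qquad V(f)=V(f;(-1,1)).
$$
Neither quantity changes when a constant is added to $f$. Each is the supremum of countably many integrals of $f$ against continuous functions. We will use the standard bounds
\begin{equation}\label{eq: m bounds}
m(f,r)\le r^2V(f),\qquad m(f,r;K)\le Cr^s\|f\|_{W^{s,1}(U)}\quad(1<s<2).
\end{equation}
In the second, $K$ ranges over the intervals in a fixed compact subset of $U$, $r$ is small, and $C$ does not depend on $K$ or $r$.

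\begin{lemma}[\bf Testing against a second derivative]\label{lem: testing}
If $\tau$ is smooth and supported in $[-\frac12,\frac12]$, and $0<r\le\frac14$, then
$$
\Big|\int f\tau''\,dx\Big|\le C\big(\|\tau''\|_\infty+r^{-2}\|\tau\|_\infty\big)\,m(f,r).
$$
\end{lemma}

\begin{proof}
Let $\vartheta$ be an even mollifier supported in $[-r,r]$, with $\int|\vartheta''|\le Cr^{-2}$. Then
$$
f-f*\vartheta=-\frac12\int\vartheta(y)\,\delta_y^2f\,dy,\qquad (f*\vartheta)''=\frac12\int\vartheta''(y)\,\delta_y^2f\,dy .
$$
Insert these in $\int f\tau''=\int(f-f*\vartheta)\tau''+\int(f*\vartheta)''\tau$.
\end{proof}

\section{Properties of the pressure on an interval: duality, stability and decoupling}\label{sec: interval}

In this section $M$ is an interval. For an incompressible flow $\Pi$, define the nonnegative function $\Theta=\Theta_\Pi\in L^1([0,1]\times M)$ by
$$
\int_0^1\!\!\int_M\psi\,\Theta\,d\vol\,dt=\E\int_0^1\psi(t,\gamma_t)\,\dot\gamma_t^2\,dt\qquad\hbox{for all bounded Borel }\psi .
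$$
So $\Theta(t,x)$ is the mean square velocity of the particles at $x$ at time $t$. We write $\Theta(t)$ for $\Theta(t,\cdot)$.

\subsection{The pressure as a Lagrange multiplier}

The facts in this subsection are the one dimensional case of Brenier's duality theory \cite{B93}. We prove them because we need test functions which reach the boundary.

For every incompressible flow and every smooth $\psi$ on $[0,1]\times M$,
\begin{equation}\label{eq: no flux}
\E\int_0^1\psi(t,\gamma_t)\,\dot\gamma_t\,dt=0 .
\end{equation}
To see this, choose $W$ with $\partial_xW=\psi$. The left side equals $\E\big[W(1,\gamma_1)-W(0,\gamma_0)-\int_0^1\partial_tW(t,\gamma_t)\,dt\big]$, which vanishes because each $\gamma_t$ has law $\vol$. Consequently \eqref{eq: Euler} reduces to $\partial_x(p+\Theta)=0$: the pressure is $-\Theta$.

\begin{proposition}[\bf Duality]\label{prop: duality}
Let $\Pi$ be a minimizer. Let $\tilde\Pi$ be a flow with the same plan and with density $1+\sigma$, where $\sigma$ is smooth on $[0,1]\times M$. Then
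\begin{equation}\label{eq: duality}
\A(\Pi)-\A(\tilde\Pi)\le\int_0^1\!\!\int_M\Theta_\Pi\,\sigma\,d\vol\,dt .
\end{equation}
Moreover, if $\Pi'$ is another minimizer for this plan, then $\Theta_\Pi-\Theta_{\Pi'}$ depends only on $t$.
\end{proposition}

\begin{proof}
The function $\sigma$ has mean zero in $x$ and vanishes at $t=0,1$. Let $S$ be its primitive in $x$ which vanishes at both ends of $M$. For small $\epsilon$, let $\Phi_\epsilon(t,\cdot)$ be the inverse of the diffeomorphism $x\mapsto x-\epsilon S(t,x)$. Then $\Phi_\epsilon=x+\epsilon S+O(\epsilon^2)$ in $C^1([0,1]\times M)$. The law $\Pi_\epsilon$ of $t\mapsto\Phi_\epsilon(t,\gamma_t)$ has the same plan as $\Pi$, and has density $1-\epsilon\sigma$. By \eqref{eq: no flux},
\begin{equation}\label{eq: first variation}
\begin{split}
\A(\Pi_\epsilon)&=\A(\Pi)+\epsilon\,\E\int_0^1\dot\gamma_t(\partial_tS+\sigma\dot\gamma_t)\,dt+O(\epsilon^2)\\
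&=\A(\Pi)+\epsilon\iint\Theta_\Pi\,\sigma\,d\vol\,dt+O(\epsilon^2).
\end{split}
\end{equation}
For $\epsilon>0$, the flow $(\Pi_\epsilon+\epsilon\tilde\Pi)/(1+\epsilon)$ is incompressible. Hence $(1+\epsilon)\A(\Pi)\le\A(\Pi_\epsilon)+\epsilon\A(\tilde\Pi)$, and letting $\epsilon\to0$ gives \eqref{eq: duality}.

For the last assertion, take any smooth compactly supported $\sigma$ with mean zero in $x$, and apply \eqref{eq: duality} with $\tilde\Pi=\Pi'_\epsilon$. By \eqref{eq: first variation} for $\Pi'$, we get $\epsilon\iint(\Theta_\Pi-\Theta_{\Pi'})\sigma\le O(\epsilon^2)$ for both signs of $\epsilon$. So this integral vanishes.
\end{proof}

\subsection{Approximation of plans by maps}

An \emph{interval exchange} is a bijection of an interval which is a translation on each piece of a finite partition into subintervals; we ignore endpoints. The next result transfers lower bounds from plans to such maps. For general results on the dependence of the pressure on the plan, see \cite{Ba}.

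\begin{proposition}[\bf Stability]\label{prop: stability}
Let $\Pi$ be a minimizer on $[-1,1]$ and let $0<r\le\frac14$. There are interval exchanges $h_N$ and minimizers $\Pi_N$ for them such that, for almost every $t$,
$$
\liminf_{N\to\infty}V(\Theta_{\Pi_N}(t))\ge V(\Theta_\Pi(t)),\qquad
\liminf_{N\to\infty}m(\Theta_{\Pi_N}(t),r)\ge m(\Theta_\Pi(t),r).
$$
\end{proposition}

\begin{proof}
Let $\eta$ be the plan of $\Pi$. Cut $[-1,1]$ into $N\ge3$ equal cells $Q_i$. Cut each $Q_i$ into intervals $Q_{ij}$ with $\vol(Q_{ij})=\eta(Q_i\times Q_j)$. Let $h_N$ be an interval exchange which translates each $Q_{ij}$ into $Q_j$; one exists because the second marginal of $\eta$ is $\vol$. The plans of the $h_N$ converge weakly to $\eta$.

We first build a competitor for $h_N$. Sample $\gamma$ from $\Pi$ and, if $(\gamma_0,\gamma_1)\in Q_i\times Q_j$, sample $X$ uniformly in $Q_{ij}$. Given $i$, the law of $(X,\gamma_0)$ is a plan on $Q_i$. Given $j$, the law of $(\gamma_1,h_N(X))$ is a plan on $Q_j$. Use Lemma~\ref{lem: connect} inside the cells to go from $X$ to $\gamma_0$ in time $1/N$, follow $\gamma$ in time $1-2/N$, and use the lemma again to reach $h_N(X)$. This flow is incompressible, so any minimizer $\Pi_N$ for $h_N$ satisfies
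$$
\A(\Pi_N)\le\frac{\A(\Pi)}{1-2/N}+\frac{16}{N}.
$$
Along a subsequence, therefore, $\Pi_N$ converges weakly to a minimizer $\Pi'$ for $\eta$, and $\A(\Pi_N)\to\A(\Pi')$.

By Skorokhod's theorem, we may realize these flows by random paths with $\gamma^N\to\gamma'$ uniformly, almost surely. The velocities converge weakly in $L^2$ of the product of the probability space with $[0,1]$. Their norms converge too, so they converge strongly. Thus, for each continuous $\psi$,
$$
\int\psi\,\Theta_{\Pi_N}(t)\,d\vol=\E\big[\psi(\gamma^N_t)|\dot\gamma^N_t|^2\big]\longrightarrow\int\psi\,\Theta_{\Pi'}(t)\,d\vol\qquad\hbox{in }L^1(dt).
$$
Along a further subsequence, the convergence holds for almost every $t$, simultaneously for the countably many $\psi$ which define $V$ and $m(\cdot,r)$. This proves the two inequalities with $\Pi'$ in place of $\Pi$. By Proposition~\ref{prop: duality}, the right sides are the same for $\Pi'$ and $\Pi$.
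\end{proof}

\subsection{Decoupling of invariant intervals}

Suppose a map leaves a subinterval invariant. A particle starting there could still leave it at intermediate times. We show that nothing is gained by doing so.

\begin{theorem}[\bf Decoupling]\label{thm: decoupling}
Let $I_j\subset[0,1]$ be countably many closed intervals with disjoint interiors. Let $h_j$ be a volume preserving map of $I_j$, and $\Pi_j$ a minimizer for $h_j$ on $I_j$. Let $h$ equal $h_j$ on $I_j$ and the identity elsewhere. Let $\Pi$ be the flow which follows $\Pi_j$ on $I_j$ and is at rest elsewhere. Then $\Pi$ is a minimizer for $h$ on $[0,1]$, and $\Theta_\Pi=\Theta_{\Pi_j}$ on $[0,1]\times I_j$.
\end{theorem}

\begin{proof}
Only minimality needs proof. Take any incompressible flow for $h$ and condition it on the event $\gamma_0\in I_j=[a,a+\ell]$. It suffices to show that the conditioned flow has action at least $\A(\Pi_j)$. Probabilities below refer to this flow.

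The law of $\gamma_t$ has Lebesgue density at most $1/\ell$. Hence
$$
F_t(x)=a+\ell\,\mathbb{P}(\gamma_t\le x)
$$
is nondecreasing and $1$-Lipschitz in $x$, and is jointly continuous in $(t,x)$. The continuous process $\tilde\gamma_t=F_t(\gamma_t)$ is uniformly distributed on $I_j$ at every time. It has the same endpoints as $\gamma$, because $F_0$ and $F_1$ are the identity on $I_j$.

Let $Q_t(u)=\inf\{x\mid F_t(x)\ge u\}$ and $R_t(u)=Q_t(u)-u$, for $a<u<a+\ell$. Since $F_t$ is $1$-Lipschitz, $R_t$ is nondecreasing, and so it has a convex primitive $W_t$. Almost surely $\gamma_t=\tilde\gamma_t+R_t(\tilde\gamma_t)$. For any two times $t,t'$, convexity gives
$$
\E\big[(\tilde\gamma_t-\tilde\gamma_{t'})R_t(\tilde\gamma_t)\big]\ge\E\big[W_t(\tilde\gamma_t)-W_t(\tilde\gamma_{t'})\big]=0,
$$
and the same holds with $t$ and $t'$ exchanged. Expanding the square, we obtain
$$
\E|\gamma_t-\gamma_{t'}|^2\ge\E|\tilde\gamma_t-\tilde\gamma_{t'}|^2 .
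$$
For a continuous path, $\int_0^1|\dot\gamma_t|^2dt$ is the increasing limit of $2^N\sum_i|\gamma_{(i+1)2^{-N}}-\gamma_{i2^{-N}}|^2$. By monotone convergence, the law of $\tilde\gamma$ has no more action than the conditioned flow. It is an incompressible flow on $I_j$ for $h_j$, so its action is at least $\A(\Pi_j)$.
\end{proof}

\section{Lower bounds on the pressure at one frequency}\label{sec: single}

In this section $M=[-1,1]$. We prove the following estimate, which is the core of the paper. If $\Theta(t)$ were semi-convex uniformly in $t$, then $m(\Theta(t),1/k)$ would be $O(k^{-2})$.

\begin{theorem}[\bf Large pressure at frequency $k$]\label{thm: single}
There is $c>0$ such that, for every sufficiently large $k$:
\begin{enumerate}
\item there is a plan whose minimizers satisfy
$$
\int_Jm(\Theta(t),1/k)\,dt\ge c\,k^{-3/2};
$$
\item there is a plan whose minimizers satisfy
$$
\int_J\big(1+k|t-\tfrac12|\big)^{-4}\,m(\Theta(t),1/k)\,dt\ge c\,k^{-2}.
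$$
\end{enumerate}
\end{theorem}

Both plans are perturbations of an explicit one due to Brenier \cite{B89} (see also \cite{BFS}), which we recall first.

\subsection{A flow of harmonic oscillators}

Set $\omega=\pi/2$ and
$$
e(t)=(\cos\omega t,\sin\omega t),\quad e(t)^\perp=(-\sin\omega t,\cos\omega t),\quad b(t)=\cos\omega t\,\sin\omega t .
$$
For $z=(z_1,z_2)$ in the unit disc, the path $\gamma^z_t=z\cdot e(t)$ stays in $[-1,1]$, joins $z_1$ to $z_2$ and solves $\ddot\gamma=-\omega^2\gamma$. Let $\eta^0$ be the projection to the plane of the uniform probability measure on the sphere $S^2$. Its density on the disc is $(2\pi\sqrt{1-|z|^2})^{-1}\ge1/(2\pi)$. By Archimedes' theorem, $\gamma^z_t$ has law $\vol$ under $\eta^0$, for every $t$.

These paths are strict minimizers of
$$
\mathcal{L}(\gamma)=\frac12\int_0^1(\dot\gamma_t^2-\omega^2\gamma_t^2)\,dt .
$$
Indeed, let $\gamma$ have endpoints $z$ and put $\xi=\gamma-\gamma^z$. Integration by parts and Poincar\'e's inequality $\pi^2\int\xi^2\le\int\dot\xi^2$ give
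\begin{equation}\label{eq: strict}
\mathcal{L}(\gamma)-\mathcal{L}(\gamma^z)=\mathcal{L}(\xi)\ge\frac38\int_0^1\dot\xi_t^2\,dt .
\end{equation}

\subsection{Oscillating perturbations}

Let $J_0=[\frac38,\frac58]$ and $z_0=2e(\frac12)$. We treat the two assertions of Theorem~\ref{thm: single} together, using a complex measure $\beta$ on $[0,1]$:
$$
\hbox{Case 1: }\ d\beta(t)=\sqrt k\,e^{ikz_0\cdot e(t)}\,1_{J_0}(t)\,dt,\qquad\qquad
\hbox{Case 2: }\ \beta=\delta_{1/2}.
$$
In both cases, for every interval $E\subset[0,1]$ and every $|z|\le1$,
\begin{equation}\label{eq: vdC}
\Big|\int_Ee^{ikz\cdot e(t)}\,d\beta(t)\Big|\le8 .
\end{equation}
This is obvious in Case 2. In Case 1, the second derivative of the phase $k(z+z_0)\cdot e(t)$ has absolute value at least $k\omega^2(2\cos\frac{\pi}{16}-1)\ge k$ on $J_0$. Then \eqref{eq: vdC} is van der Corput's lemma, which states that $|\int_Ee^{i\varphi}|\le8\lambda^{-1/2}$ if $|\varphi''|\ge\lambda$ on $E$ \cite[Ch.~VIII, \S1]{St}.

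The time profile of the density perturbation will be
$$
\rho_k(t)=\int\big(1+k|t-t'|\big)^{-4}\,d|\beta|(t').
$$
Directly from the definitions,
\begin{equation}\label{eq: profile}
\int_0^1\rho_k\,dt\le Ck^{-1/2},\qquad \rho_k\le Ck^{-3}\ \hbox{ outside }J,\qquad \rho_k\le Ck^{-1/2}\ \hbox{ in Case 1}.
\end{equation}

Fix a smooth $\chi\ge0$, compactly supported in $\{|z|<\frac12\}$, with $\chi(0)>0$. Define
$$
\Lambda(z)=\int e^{ikz\cdot e(t)}\,d\beta(t),\qquad F=\chi\,{\rm Re}\,\Lambda,\qquad G=-k^{-2}\partial_1\partial_2F .
$$
We denote the Radon transform by $\mathcal{R}G(t,x)=\int_\R G\big(xe(t)+ve(t)^\perp\big)\,dv$.

\begin{lemma}[\bf Properties of the perturbation]\label{lem: perturbation}
For all sufficiently large $k$,
\begin{enumerate}
\item $|G|\le C$;
\item $|\mathcal{R}F(t,x)|+|\mathcal{R}G(t,x)|\le C\rho_k(t)$;
\item $|\int\Lambda G\,dz|\ge c$.
\end{enumerate}
\end{lemma}

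\begin{proof}
Each of $F$ and $G$ has the form ${\rm Re}\int\alpha(t',z)e^{ikz\cdot e(t')}d\beta(t')$. Here $\alpha$ is supported in $|z|<\frac12$, and all its derivatives are bounded independently of $k\ge1$. Assertion 1 follows from \eqref{eq: vdC} and an integration by parts in $t'$.

On the line $z=xe(t)+ve(t)^\perp$, the phase $kz\cdot e(t')$ is affine in $v$, with slope $k\sin\omega(t'-t)$. This slope is at least $k|t-t'|$ in absolute value. Four integrations by parts in $v$ give assertion 2.

For assertion 3, write $\hat\chi(\zeta)=\int\chi(z)e^{iz\cdot\zeta}dz$. Moving both derivatives from $F$ to $\Lambda$, we find
\begin{align*}
2\int\Lambda G\,dz&=\iint b(t)\,\hat\chi\big(k(e(t)-e(t'))\big)\,d\beta(t)\,d\bar\beta(t')\\
&\qquad+\iint b(t)\,\hat\chi\big(k(e(t)+e(t'))\big)\,d\beta(t)\,d\beta(t').
\end{align*}
The second term tends to $0$, since $|e(t)+e(t')|\ge\sqrt2$ and $\hat\chi$ decays rapidly. In Case 2 the first term is $\frac12\int\chi>0$. In Case 1, put $\chi_0=\chi(\cdot-z_0)$. The first term is then
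$$
k\int_{J_0}\int_{J_0}b(t)\,\hat\chi_0\big(k(e(t)-e(t'))\big)\,dt'\,dt .
$$
Substitute $t'=t-u/k$. The argument of $\hat\chi_0$ has norm at least $|u|$ and converges to $u\omega e(t)^\perp$. By dominated convergence and Fourier inversion, the limit is
$$
\int_{J_0}b(t)\int_\R\hat\chi_0\big(u\omega e(t)^\perp\big)\,du\,dt=\frac{2\pi}{\omega}\int_{J_0}b(t)\int_\R\chi_0(re(t))\,dr\,dt .
$$
This is positive, because $\chi_0\ge0$ and $\chi_0(2e(\frac12))=\chi(0)>0$.
\end{proof}

\subsection{Proof of the lower bounds}

\begin{proof}[\bf Proof of Theorem~\ref{thm: single}]
By assertion 1 of Lemma~\ref{lem: perturbation}, we can fix $\epsilon>0$, independent of $k$, such that
$$
\eta=\eta^0+\epsilon\,G\,dz
$$
is nonnegative. Since $G$ is a mixed derivative of a compactly supported function, $\eta$ has the same marginals as $\eta^0$, and so it is a plan. Let $\tilde\Pi$ be the law of $\gamma^z$ when $z$ has law $\eta$. This flow has plan $\eta$ and smooth density $1+\sigma$, where $\sigma=2\epsilon\mathcal{R}G$. Using $\mathcal{R}(\partial_iF)=e_i(t)\,\partial_x\mathcal{R}F$ and assertion 2 of the lemma, we have
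\begin{equation}\label{eq: sigma}
\sigma=k^{-2}\partial_x^2\tau,\qquad\tau=-2\epsilon\,b(t)\,\mathcal{R}F,\qquad|\sigma|+|\tau|\le C\rho_k(t),
\end{equation}
and $\tau$ is supported in $|x|\le\frac12$.

Let $\Pi$ be a minimizer for $\eta$. For a path $\gamma$ sampled from $\Pi$, write $z=(\gamma_0,\gamma_1)$ and $\xi=\gamma-\gamma^z$. We first show that $\xi$ cannot be too small. By incompressibility,
$$
\E\int e^{ik\gamma_t}\,d\beta(t)=\int\Lambda\,d\eta^0,\qquad\hbox{whereas}\qquad
\E\int e^{ik\gamma^z_t}\,d\beta(t)=\int\Lambda\,d\eta .
$$
The difference has absolute value $\epsilon|\int\Lambda G\,dz|\ge c$. On the other hand, $e^{ik\xi_t}-1=\int_0^tik\dot\xi_ue^{ik\xi_u}du$, so Fubini's theorem and \eqref{eq: vdC} give
\begin{align*}
\Big|\int\big(e^{ik\gamma_t}-e^{ik\gamma^z_t}\big)\,d\beta(t)\Big|
&=\Big|\int_0^1k\dot\xi_ue^{ik\xi_u}\int_{(u,1]}e^{ikz\cdot e(t)}\,d\beta(t)\,du\Big|\\
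&\le8k\int_0^1|\dot\xi_u|\,du .
\end{align*}
By the Cauchy-Schwarz inequality, $\E\int_0^1\dot\xi_t^2\,dt\ge ck^{-2}$. Now take expectations in \eqref{eq: strict}. Since $\Pi$ has density $1$ and $\tilde\Pi$ has density $1+\sigma$, we get
$$
\A(\Pi)-\A(\tilde\Pi)+\frac{\omega^2}{2}\iint x^2\sigma\,d\vol\,dt\ge ck^{-2}.
$$
The double integral equals $2k^{-2}\iint\tau\,d\vol\,dt$, which is $O(k^{-5/2})$ by \eqref{eq: profile} and \eqref{eq: sigma}. For large $k$, Proposition~\ref{prop: duality} therefore yields
\begin{equation}\label{eq: pairing}
\int_0^1\!\!\int\Theta\,\sigma\,d\vol\,dt\ge ck^{-2}.
\end{equation}

The times outside $J$ contribute $O(k^{-3})$ to \eqref{eq: pairing}, because $|\sigma|\le Ck^{-3}$ there, and $\iint\Theta\,d\vol\,dt=2\A(\Pi)\le16$ by Lemma~\ref{lem: connect}. For $t\in J$, we apply Lemma~\ref{lem: testing} with $r=1/k$ and use \eqref{eq: sigma}. The result is
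$$
\int_J\rho_k(t)\,m(\Theta(t),1/k)\,dt\ge ck^{-2}.
$$
In Case 1 we have $\rho_k\le Ck^{-1/2}$, which proves assertion 1. In Case 2 this is assertion 2.
\end{proof}

\section{Failure of semi-concavity on the cube and the torus}\label{sec: main}

We can now state the main result. The period of the torus is chosen for convenience and can be changed by scaling.

\begin{theorem}[\bf A counterexample to Brenier's conjecture]\label{thm: main}
Let $n\ge1$, and let $M$ be $[0,1]^n$ or $(\R/2\Z)^n$. There is a volume preserving map $h:M\to M$, bijective up to null sets, whose pressure $p$ has the following properties in every open set $U\subset{\rm int}\,M$ that meets $\{x_1=\frac12\}$.
\begin{enumerate}
\item For almost every $t\in(0,1)$, the distribution $\partial_1^2p(t,\cdot)$ is not a locally finite measure on $U$. In particular, $p(t,\cdot)$ is neither semi-concave on $U$ nor a difference of semi-concave functions.
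\item If $1\le q\le\infty$ and $s>\min\{\frac32,1+\frac1q\}$, then $p\notin L^q(J;W^{s,1}(U))$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm: single} only gives information after integration in time. To reach almost every time, we place many time-shifted copies of the same flow side by side.

\begin{lemma}[\bf Spreading over almost all times]\label{lem: spreading}
For any $R,\delta>0$ there are interval exchanges $h_1,\dots,h_N$ of $[-1,1]$, with minimizers $\Pi_1,\dots,\Pi_N$, such that
$$
\frac1N\sum_{i=1}^NV(\Theta_{\Pi_i}(t))\ge R
$$
for all $t\in[0,1]$ outside a set of measure at most $\delta$.
\end{lemma}

\begin{proof}
By assertion 1 of Theorem~\ref{thm: single} and \eqref{eq: m bounds}, there is a minimizer $\Pi$ with $\int_JV(\Theta_\Pi(t))\,dt\ge ck^{1/2}$. Take $k$ large, and then $L$ large, so that the bounded function $v(t)=\min\{V(\Theta_\Pi(t)),L\}$ satisfies $\int_Jv\ge64R$.

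For $0\le u\le\frac34$, let $\Pi^u$ be the law of $t\mapsto\gamma_{u+t/4}$. It is a minimizer, and
$$
\Theta_{\Pi^u}(t)=\tfrac1{16}\Theta_\Pi(u+\tfrac t4).
$$
For each $t\in[0,1]$, the interval $[\frac t4,\frac34+\frac t4]$ contains $J$. Hence the mean of $v(u+\frac t4)$ over $u\in[0,\frac34]$ is at least $64R$. If $u_1,\dots,u_N$ are independent and uniform in $[0,\frac34]$, the average $\frac1N\sum_iv(u_i+\frac t4)$ has variance at most $L^2/N$. By Chebyshev's inequality and Fubini's theorem, we can choose $N$ and the $u_i$ so that this average is at least $32R$ outside a set of times of measure $\delta/2$.

Finally, apply Proposition~\ref{prop: stability} to each $\Pi^{u_i}$. It provides an interval exchange $h_i$ and a minimizer $\Pi_i$ with $V(\Theta_{\Pi_i}(t))\ge\frac1{32}v(u_i+\frac t4)$ outside a set of measure $\delta/(2N)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm: main}]
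We begin with $M=[0,1]$. Suppose a minimizer on $[-1,1]$ is transplanted affinely to an interval with centre $a$ and half-length $\ell$. Then $\Theta$ becomes $\ell^2\Theta(t,(x-a)/\ell)$. So $V$ is multiplied by $\ell$, and $m(\cdot,r)$ is multiplied by $\ell^3$ when it is evaluated at scale $\ell r$ on the middle half of the new interval.

Choose disjoint closed intervals $I_j\subset(0,1)$ converging to the point $\frac12$, with half-lengths $\ell_j$ and middle halves $K_j$. Choose $k_j\ge\ell_j^{-j}$ large enough for Theorem~\ref{thm: single}, and put $r_j=\ell_j/k_j$. We fill the intervals in three ways.
\begin{itemize}
\item If $j\equiv0\pmod3$, apply Lemma~\ref{lem: spreading} with $R=j/\ell_j$ and $\delta=2^{-j}$. Cut $I_j$ into $N$ equal intervals and transplant $h_i$ and $\Pi_i$ to the $i$-th of them.
\item If $j\equiv1\pmod3$, use assertion 1 of Theorem~\ref{thm: single} with $k=k_j$. By Proposition~\ref{prop: stability} and Fatou's lemma, its inequality holds, with $c/2$ in place of $c$, for a minimizer for some interval exchange. Transplant these to $I_j$.
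\item If $j\equiv2\pmod3$, do the same with assertion 2.
\end{itemize}
Let $h$ be the resulting map, extended by the identity. By Theorem~\ref{thm: decoupling}, the glued flow $\Pi$ is a minimizer for $h$. The pressure is $-\Theta$, where $\Theta=\Theta_\Pi$ agrees with the transplanted function on each piece.

For $j\equiv0$ we have $V(\Theta(t);{\rm int}\,I_j)\ge j$ outside a set of times of measure $2^{-j}$. By the Borel-Cantelli lemma, for almost every $t$ this holds for all large $j\equiv0$. Every neighbourhood of $\frac12$ contains $I_j$ for large $j$, and assertion 1 follows.

For assertion 2 we may assume $s<2$. If $s>\frac32$, then along $j\equiv1$,
$$
r_j^{-s}\int_Jm(\Theta(t),r_j;K_j)\,dt\ge c\,\ell_j^{3}\,k_j^{s-3/2}\longrightarrow\infty .
$$
The function $(1+k|t-\frac12|)^{-4}$ has norm at most $Ck^{-1+1/q}$ in the dual of $L^q$. So if $s>1+\frac1q$, H\"older's inequality gives, along $j\equiv2$,
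$$
r_j^{-s}\,\big\|m(\Theta(t),r_j;K_j)\big\|_{L^q(J)}\ge c\,\ell_j^{3}\,k_j^{s-1-1/q}\longrightarrow\infty .
$$
In either case, \eqref{eq: m bounds} shows that $p\notin L^q(J;W^{s,1}(U))$, whatever function of $t$ is added to $p$.

On the cube $[0,1]^n$, use the map $(h(x_1),x_2,\dots,x_n)$, and the flow which follows $\Pi$ in the first coordinate and is at rest in the others. On the torus, first extend $h$ to $[-1,1]$ by $h(-x)=-h(x)$, and multiply the paths of $\Pi$ by an independent uniform random sign. In both cases we obtain a minimizer. Indeed, given any competitor, the distance of its first coordinate from $0$ is an incompressible flow for $h$ on $[0,1]$, with no larger action. For this minimizer, \eqref{eq: Euler} and \eqref{eq: no flux} show that $p=-\Theta(t,x_1)$ on $\{0<x_1<1\}$, up to a distribution in $t$. Averaging against a test function of $(x_2,\dots,x_n)$ reduces both assertions to the case $n=1$.
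\end{proof}

\begin{remark}
The $I_j$ can be taken in any neighbourhood of $\frac12$, so $h$ can be made uniformly as close to the identity as we wish. Assertion 2 with $q=\infty$ shows that $\nabla p$ is not H\"older continuous in space, uniformly in $t\in J$, for any exponent.
\end{remark}

\section{Absence of uniform bounds on closed Riemannian manifolds}\label{sec: manifold}

The decoupling theorem is one dimensional, but the echo is not. We close by showing that the uniform semi-convexity used in \cite{KP} has no counterpart for the pressure, whatever the curvature or topology of $M$. A function $f$ is called $L$-semi-concave if $\nabla^2f\le L$.

\begin{theorem}[\bf No uniform semi-concavity]\label{thm: manifold}
Let $M$ be a closed connected Riemannian manifold of dimension $n\ge1$, and let $L>0$. There is a plan, admitting minimizers, which has no pressure $p$ that is integrable on $J\times M$ with $p(t,\cdot)$ $L$-semi-concave for almost every $t\in J$.
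\end{theorem}

We will use Moser's construction \cite{Mo}. Given smooth families $\rho_0(t,\cdot)$ and $\rho_1(t,\cdot)$ of positive probability densities, let $\Psi_t$ be the flow, from $u=0$ to $u=1$, of the vector field
$$
\frac{\nabla\Delta^{-1}(\rho_0-\rho_1)}{(1-u)\rho_0+u\rho_1}.
$$
Then $\Psi_t$ pushes $\rho_0\vol$ to $\rho_1\vol$, and it is the identity at those times at which $\rho_0=\rho_1$.

\begin{lemma}[\bf Duality on a manifold]\label{lem: duality M}
Let $\Pi$ be a minimizer and $p$ a pressure for its plan. If $\tilde\Pi$ has the same plan and has density $1+\sigma$, with $\sigma\in C_c^\infty((0,1)\times M)$, then $\A(\Pi)-\A(\tilde\Pi)\le-\langle p,\sigma\rangle$.
\end{lemma}

\begin{proof}
Let $\Pi_\epsilon$ be the image of $\Pi$ under the Moser maps from $1$ to $1-\epsilon\sigma$. The first variation of these maps is $w=\nabla\Delta^{-1}\sigma$. By \eqref{eq: Euler}, $\A(\Pi_\epsilon)=\A(\Pi)-\epsilon\langle p,\sigma\rangle+O(\epsilon^2)$. Now compare $\Pi$ with the incompressible flow $(\Pi_\epsilon+\epsilon\tilde\Pi)/(1+\epsilon)$, as in Proposition~\ref{prop: duality}.
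\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm: manifold}]
For $(x,v)\in TM$, let $\gamma_t=\exp_x((t-\frac12)v)$. Fix $\delta>0$, smaller than the injectivity radius, such that whenever $|v|\le\delta$,
\begin{equation}\label{eq: midpoint}
d^2(\gamma_0,y)+d^2(y,\gamma_1)\ge\tfrac12|v|^2+d^2(x,y)\qquad\hbox{for all }y\in M.
\end{equation}
This holds for small $\delta$. On $B_{10\delta}(x)$, the left side has Hessian at least $2$ and has a critical point at $x$, with value $\frac12|v|^2$. Outside this ball, the triangle inequality suffices.

Let $\psi(|v|)$ be a smooth probability density on $\R^n$ supported in $|v|\le\delta$, and define
$$
\mathcal{M}_uf(x)=\int_{T_xM}f(\exp_xuv)\,\psi(|v|)\,dv .
$$
By Liouville's theorem, $\mathcal{M}_u$ is self-adjoint. For $0<|u|\le\frac12$ it has a smooth kernel, depending smoothly on $u$. Fix a chart with coordinates $y_1,\dots,y_n$ and a nonzero smooth function $0\le\zeta\le1$ compactly supported in it. Put
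$$
g=\frac14\Big(\zeta\cos ky_1-\int\zeta\cos ky_1\,d\vol\Big).
$$
Choose $(x,v)$ with law $(1+g(x))\psi(|v|)\,dv\,d\vol(x)$. Then $\gamma_t$ has density $1+\sigma$, where $\sigma(t,\cdot)=\mathcal{M}_{t-1/2}\,g$. For each fixed $\kappa>0$, integration by parts in $y_1$ shows that $\sigma$ and each of its derivatives are $O(k^{-3})$ on $\{|t-\frac12|\ge\kappa\}$.

Take $0\le\theta\le1$ smooth, compactly supported in the interior of $J$ and equal to $1$ near $\frac12$. Let $\Psi_t$ be the Moser maps from $1+\sigma$ to $1+\theta\sigma$. They are within $O(k^{-3})$ of the identity in $C^1([0,1]\times M)$. Let $\tilde\Pi$ be the law of $t\mapsto\Psi_t(\gamma_t)$, and let $\eta$ be its plan. Then
$$
\A(\tilde\Pi)=\tfrac12\E|v|^2+O(k^{-3}).
$$
Replacing $\theta$ by $0$ produces an incompressible flow with the same plan, so $\eta$ has a minimizer $\Pi$.

Couple a path $\gamma'$ of law $\Pi$ with $(x,v)$, so that $\gamma'$ joins $\Psi_0(\gamma_0)$ to $\Psi_1(\gamma_1)$. The action of $\gamma'$ is at least $d^2(\gamma'_0,\gamma'_{1/2})+d^2(\gamma'_{1/2},\gamma'_1)$. Hence \eqref{eq: midpoint} gives
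$$
\A(\Pi)-\A(\tilde\Pi)\ge\E\,d^2(x,\gamma'_{1/2})-O(k^{-3}).
$$
Since $x$ has density $1+g$ and $\gamma'_{1/2}$ has density $1$,
$$
c\le\int g^2\,d\vol=\E\big[g(x)-g(\gamma'_{1/2})\big]\le Ck\,\E\,d(x,\gamma'_{1/2}).
$$
By Lemma~\ref{lem: duality M}, for large $k$ every pressure of $\eta$ satisfies
\begin{equation}\label{eq: pairing M}
|\langle p,\theta\sigma\rangle|\ge ck^{-2}.
\end{equation}

Suppose that $p(t,\cdot)$ is $L$-semi-concave for almost every $t\in J$. We may subtract its mean, since $\sigma(t,\cdot)$ has mean zero. An $L$-semi-concave function on $M$ has oscillation at most $\frac12L\,\diam(M)^2$, as one sees by starting from its minimum, and it is therefore $CL$-Lipschitz. In a local orthonormal frame, $\mathcal{M}_uf$ is an average of compositions of $f$ with maps bounded in $C^2$. So $\mathcal{M}_{t-1/2}\,p(t,\cdot)$ is bounded, Lipschitz and semi-concave, with constants at most $CL$. In the chart, its second derivatives are thus measures of mass at most $CL$ on the support of $\zeta$. Two integrations by parts in $y_1$ give
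$$
\Big|\int p(t,\cdot)\,\sigma(t,\cdot)\,d\vol\Big|=\Big|\int g\,\mathcal{M}_{t-1/2}\,p(t,\cdot)\,d\vol\Big|\le CLk^{-2}.
$$
Use this bound for $|t-\frac12|<\kappa$, and the bound $|\sigma|\le C_\kappa k^{-3}$ at the remaining times. We obtain
$$
|\langle p,\theta\sigma\rangle|\le CL\big(\kappa k^{-2}+C_\kappa k^{-3}\big).
$$
Choosing $\kappa$ small and then $k$ large, both depending only on $M$ and $L$, contradicts \eqref{eq: pairing M}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} M.~Agueh and G.~Carlier. Barycenters in the Wasserstein space. {\em SIAM J. Math. Anal.}, 43:904--924, 2011.

\bibitem{AF08} L.~Ambrosio and A.~Figalli. On the regularity of the pressure field of Brenier's weak solutions to incompressible Euler equations. {\em Calc. Var. Partial Differential Equations}, 31:497--509, 2008.

\bibitem{AF09} L.~Ambrosio and A.~Figalli. Geodesics in the space of measure-preserving maps and plans. {\em Arch. Ration. Mech. Anal.}, 194:421--462, 2009.

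\bibitem{Ar} V.~I. Arnold. Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits. {\em Ann. Inst. Fourier}, 16:319--361, 1966.

\bibitem{Ba} A.~Baradat. Continuous dependence of the pressure field with respect to endpoints for ideal incompressible fluids. {\em Calc. Var. Partial Differential Equations}, 58, 2019.

\bibitem{BFS} M.~Bernot, A.~Figalli and F.~Santambrogio. Generalized solutions for the Euler equations in one and two dimensions. {\em J. Math. Pures Appl.}, 91:137--155, 2009.

\bibitem{B89} Y.~Brenier. The least action principle and the related concept of generalized flows for incompressible perfect fluids. {\em J. Amer. Math. Soc.}, 2:225--255, 1989.

\bibitem{B93} Y.~Brenier. The dual least action problem for an ideal, incompressible fluid. {\em Arch. Rational Mech. Anal.}, 122:323--351, 1993.

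\bibitem{B99} Y.~Brenier. Minimal geodesics on groups of volume-preserving maps and generalized solutions of the Euler equations. {\em Comm. Pure Appl. Math.}, 52:411--452, 1999.

\bibitem{B13} Y.~Brenier. Remarks on the minimizing geodesic problem in inviscid incompressible fluid mechanics. {\em Calc. Var. Partial Differential Equations}, 47:55--64, 2013.

\bibitem{B20} Y.~Brenier. {\em Examples of hidden convexity in nonlinear PDEs}. Lecture notes, 2020.

\bibitem{GOM} R.~W. Gould, T.~M. O'Neil and J.~H. Malmberg. Plasma wave echo. {\em Phys. Rev. Lett.}, 19:219--222, 1967.

\bibitem{HLZ} B.-X. Han, D.-Y. Liu and Z.-N. Zhu. On the geometry of Wasserstein barycenter I. Preprint, arXiv:2412.01190.

\bibitem{KP} Y.-H. Kim and B.~Pass. Wasserstein barycenters over Riemannian manifolds. {\em Adv. Math.}, 307:640--683, 2017.

\bibitem{Mo} J.~Moser. On the volume elements on a manifold. {\em Trans. Amer. Math. Soc.}, 120:286--294, 1965.

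\bibitem{MV} C.~Mouhot and C.~Villani. On Landau damping. {\em Acta Math.}, 207:29--201, 2011.

\bibitem{P13} B.~Pass. Optimal transportation with infinitely many marginals. {\em J. Funct. Anal.}, 264:947--963, 2013.

\bibitem{Sh} A.~I. Shnirelman. The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid. {\em Mat. Sb.}, 128(170):82--109, 1985.

\bibitem{St} E.~M. Stein. {\em Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}. Princeton University Press, 1993.

\end{thebibliography}

\end{document}
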